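\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\zon}{\{0,1\}^n}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dt}{dt}
\newcommand{\myalgo}[2]{\par\bigskip\noindent\fbox{\begin{minipage}{0.96\textwidth}{\bf #1}\\ #2\end{minipage}}\par\bigskip}

\begin{document}

\title{Smooth Boolean functions are shallow:\\ formula depth is at most linear in sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Boolean function has sensitivity at most $s$ if, at every input, at most $s$ of the single-bit flips change its value. Gopalan, Nisan, Servedio, Talwar and Wigderson proved that such a function of $n$ variables has formulas of depth $O(s\log n)$. In terms of $s$ alone this gives depth $O(s^2)$ and size $2^{O(s^2)}$, and Huang's proof of the sensitivity conjecture leads to the same bounds.

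We obtain bounds that are optimal up to the constants hidden in $O(s)$:
\begin{itemize}
\item Every sensitivity $s$ function has a De Morgan formula of depth $O(s)$, and hence formulas and circuits of size $2^{O(s)}$.
\item There are only $n^{2^{O(s)}}$ sensitivity $s$ functions of $n$ variables. This answers a question of Gopalan et al.
\item Sensitivity $s$ functions can be locally self-corrected from worst-case noise of rate $2^{-O(s)}$ with $2^{O(s)}$ queries, whatever the number of variables.
\end{itemize}
The formulas come from a Karchmer--Wigderson protocol in which two players gradually overwrite their inputs with common random bits, while keeping their function values different.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A coordinate $i$ is \emph{sensitive} for $f:\zon\to\zo$ at $x$ if $f(x)\ne f(x\oplus e_i)$. The \emph{sensitivity} $s(f)$ is the largest number of sensitive coordinates at any one point. We write $\calF(s,n)$ for the set of $n$-variable functions with $s(f)\le s$, and call its members sensitivity $s$ functions.

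How hard can such a function be to compute? The class contains every function of $s$ variables. By counting, some of its members need circuits of size $\Omega(2^s/s)$ and formulas of depth $(1-o(1))s$. The first general upper bounds are due to Gopalan, Nisan, Servedio, Talwar and Wigderson \cite{GNSTW}. They showed that a sensitivity $s$ function is determined by its restriction to a Hamming ball of radius $2s$, has circuits of size $O(sn^{2s+1})$, and has formulas of depth $O(s\log n)$. Since only $2^{O(s)}$ variables can be relevant \cite{Simon}, the depth is $O(s^2)$ and the size is $2^{O(s^2)}$. Their estimates for the size of the class left a similar gap, and they asked whether
\begin{equation}\label{eq:question}
|\calF(2\log n,n)|=2^{n^{\omega(1)}}.
\end{equation}

Huang \cite{Huang} has since proved the sensitivity conjecture, in the form $\deg(f)\le s(f)^2$. This does not close these gaps. The $s$-way AND of $s$-way ORs has sensitivity $s$, while its degree and decision tree depth are both $s^2$. A linear bound on formula depth therefore cannot come from bounding either of those measures.

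\subsection{Our Results}

Our main theorem says that, up to a constant factor in the depth, sensitivity $s$ functions are no harder than functions of $s$ variables.

\begin{Thm}\label{thm:main}
Every sensitivity $s$ function has a De Morgan formula of depth $O(s)$. In particular, it has formulas and circuits of size $2^{O(s)}$.
\end{Thm}

Sensitivity is at most block sensitivity and certificate complexity, so formula depth is at most linear in these measures too. Counting formulas gives a negative answer to question \eqref{eq:question}.

\begin{Cor}\label{cor:count}
For all $s\ge1$ and $n\ge2$ we have $|\calF(s,n)|\le n^{2^{O(s)}}$. In particular, $|\calF(2\log n,n)|\le 2^{n^{O(1)}}$.
\end{Cor}

This matches the lower bound $(n-s+1)^{2^{s-1}}$ of \cite{GNSTW}, up to the constant in the top exponent.

We also determine the query complexity of local self-correction, for which \cite{GNSTW} gave the bound $(n/s)^{O(s)}$. Let $\delta(f,g)$ denote the fraction of points on which $f$ and $g$ differ.

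\begin{Thm}\label{thm:correct}
There is a constant $\kappa$ and a randomized algorithm with the following guarantee. It is given $s$, a point $x\in\zon$, and an oracle for a function $\tilde f$ with $\delta(\tilde f,f)\le 2^{-\kappa s}$ for some $f\in\calF(s,n)$. It makes $2^{O(s)}$ non-adaptive queries and returns $f(x)$ with probability at least $0.99$.
\end{Thm}

For large $n$, $2^{\Omega(s)}$ queries are necessary (see Section \ref{sec:correct}). All three results follow from one construction: a shallow random formula, independent of $f$, that evaluates $f$ at any given point from its values at random points.

\begin{Thm}\label{thm:universal}
For all $s\ge1$ and $n\ge2$ there is an $L=O(s+\log n)$ and a distribution over tuples $(\Phi,q_1,\dots,q_{2^L})$ with the following properties. The formula $\Phi$ has depth at most $L$. Each $q_j$ is, on its own, uniformly distributed in $\zon$. For every $f\in\calF(s,n)$ and every $x\in\zon$,
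\[
\Pr\big[\Phi\big(x,f(q_1),\dots,f(q_{2^L})\big)\ne f(x)\big]\le 1/1000 .
\]
\end{Thm}

We prove this by giving a protocol for the Karchmer--Wigderson game. Alice and Bob hold inputs with different function values, and look for a coordinate where the inputs differ. They split the variables at random into $O(s+\log n)$ batches. They then overwrite one batch after another with common bits, always keeping the two function values different. On a typical batch each player sees a very shallow decision tree, so this is usually cheap.

The difficult case is when each player's value hinges on a single variable of the batch, and the two variables have different values. If they are the same variable, the game is over. Otherwise the batch can be overwritten. However, comparing the two names costs $\log n$ bits, which we cannot afford in every batch. The players instead compare longer and longer hashes of the names. If the hashes first differ at length $c$, we show how to use the preceding collision to overwrite typically $\Omega(c)$ batches at once. Thus a long comparison is paid for by a long step forward.

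\subsection{Related Work}

The bounds of \cite{GNSTW} quoted above are the best general bounds on circuit size and formula depth in terms of sensitivity that we have found in the literature. For counting, one can do better by combining their ball theorem with \cite{Huang}: a decision tree of depth $s^{O(1)}$ has only $s^{O(s)}$ nodes that are reached by inputs of weight at most $2s$. This gives $|\calF(s,n)|\le n^{s^{O(s)}}$, which does not decide \eqref{eq:question}. In contrast with Theorem \ref{thm:main}, certificate complexity can be cubic in sensitivity \cite{Pab}, and block sensitivity can be superquadratic \cite{OAI}.

Gopalan, Servedio, Tal and Wigderson \cite{GSTW} proved a switching lemma for low-sensitivity functions under uniformly random restrictions. We need a version in which the fixed variables take worst-case values, and we derive it from a bound on the number of minimal sensitive blocks. Blocks of bounded size were studied by Kenyon and Kutin \cite{KK}. Chakraborty and G\'al \cite{CG} recently gave nearly tight bounds on the number of minimal blocks, and applied them to DNF size and decision tree size. Our Lemma \ref{lem:blocks} is a bound of the same kind, which we prove in the form we need.

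Several of our tools are standard. Fixing variables in random batches goes back to Ajtai and Wigderson \cite{AW}; see Hatami and Tal \cite{HT} for pseudorandom generators for low-sensitivity functions. Hashing variables into buckets and testing the influence of a bucket comes from junta testing \cite{FKRSS}. Isolating Fourier coefficients with a random linear map is as in \cite{GOSSW}. Our self-corrector uses the error reduction of \cite{GNSTW} as a subroutine.

\subsection{Preliminaries}

Throughout, $s\ge1$, $n\ge2$, logarithms are to base $2$, and $\rho=\lceil\log n\rceil$. Formulas have AND and OR gates of fan-in two, with literals or constants at the leaves. We write $\one_E$ for the indicator vector of $E\subseteq[n]$, and $y[W\leftarrow a]$ for the point that agrees with $a$ on $W$ and with $y$ elsewhere. The restriction
\[
f_{y,W}(a)=f(y[W\leftarrow a])
\]
is regarded as a function on all of $\zon$.

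Let $\Inf_E(F)=\Pr_a[F(a)\ne F(a\oplus\one_E)]$ for uniform $a$. Put $\Inf_i=\Inf_{\{i\}}$ and $I(F)=\sum_i\Inf_i(F)$. By the triangle inequality,
\begin{equation}\label{eq:triangle}
\Inf_E(F)\le\sum_{j\in E}\Inf_j(F),\qquad
\Inf_E(F)\ge \Inf_i(F)-\sum_{j\in E\setminus\{i\}}\Inf_j(F)\quad\text{for } i\in E.
\end{equation}
Let $R(F)$ be the set of variables on which $F$ depends, and let $\dt(F)$ be its decision tree depth.

We take Fourier expansions over the field $\F_3$, so that a sum of any number of terms can be communicated in two bits. Every $F:\zon\to\zo\subset\F_3$ is uniquely $\sum_{S\subseteq R(F)}\hat F(S)\chi_S$, where $\chi_S(a)=(-1)^{\sum_{i\in S}a_i}$ and $\hat F(S)\in\F_3$.

If $\dt(F)\le k$, then $I(F)\le k$ and $|R(F)|\le2^k$. Expanding the indicator of each leaf shows that $F$ has at most $4^k$ nonzero Fourier coefficients. Also $\Inf_i(F)\ge4^{-k}$ for every $i\in R(F)$, as one sees by fixing the variables read at the two ends of a sensitive edge.

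A \emph{$p$-random subset} $Y$ of $V$ contains each element independently with probability $p$. For any real function $\Psi$ on subsets of $V$, Russo's formula states that
\begin{equation}\label{eq:russo}
(1-p)\frac{d}{dp}\E[\Psi(Y)]=\E\sum_{j\in V\setminus Y}\big(\Psi(Y\cup\{j\})-\Psi(Y)\big).
\end{equation}

We use the following known results.

\begin{Thm}[\cite{Simon}]\label{thm:simon}
A sensitivity $s$ function depends on at most $s4^s\le 8^s$ variables.
\end{Thm}

\begin{Thm}[\cite{KW}]\label{thm:kw}
Let $X_0,X_1\subseteq\zo^N$ be disjoint. Suppose that when Alice holds $u\in X_1$ and Bob holds $v\in X_0$, a deterministic protocol uses at most $L$ bits and outputs a position where $u$ and $v$ differ. Then some formula of depth at most $L$ equals $1$ on $X_1$, equals $0$ on $X_0$, and reads only positions that the protocol can output.
\end{Thm}

\section{Structural properties of low sensitivity functions}

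In this section $f\in\calF(s,n)$ is fixed.

\subsection{Counting minimal blocks}

A \emph{minimal block} at $x$ is an inclusion-minimal set $B$ with $f(x\oplus\one_B)\ne f(x)$.

\begin{Lem}\label{lem:blocks}
At every point there are at most $(15s)^\ell$ minimal blocks of size $\ell\ge1$.
\end{Lem}

\begin{proof}
Translate the point to $0^n$, and identify points with subsets of $[n]$. For $T\subseteq[n]$, let $A_T(y)=1$ if every $i\in T$ is sensitive at $y$, and $A_T(y)=0$ otherwise. With $Y$ a $p$-random subset of $[n]\setminus T$, define
\[
a_T(p)=\E[A_T(T\cup Y)],\qquad N_k(p)=\sum_{|T|=k}a_T(p).
\]
Then $N_0=1$. A minimal block $B$ has $a_B(0)=1$, so it suffices to bound $N_\ell(0)$.

Let $|T|=k$ and $y\supseteq T$. Let $Z$ be the set of coordinates that are sensitive at $y$ or at some $y\setminus\{i\}$ with $i\in T$. Then $|Z|\le(k+1)s$. We claim that for $j\notin y$,
\begin{equation}\label{eq:pointwise}
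A_{T\cup\{j\}}(y\cup\{j\})\le A_T(y\cup\{j\})-A_T(y)+A_T(y)\cdot\one[j\in Z].
\end{equation}
If $A_T(y)=0$ or $j\in Z$, the right side equals $A_T(y\cup\{j\})$ and the claim is clear. Otherwise, adding $j$ changes $f$ at none of the $k+1$ points that define $Z$. Then $A_T(y\cup\{j\})=1$ and $j$ is not sensitive at $y\cup\{j\}$, so both sides vanish.

Sum \eqref{eq:pointwise} over $j\notin y$ and average over $y=T\cup Y$. By \eqref{eq:russo},
\[
(1-p)\sum_{j\notin T}a_{T\cup\{j\}}(p)\le(1-p)\,a_T'(p)+(k+1)s\,a_T(p).
\]
Now sum over $T$. For $k\le\ell$ and $p\le1/2$ we get $(k+1)N_{k+1}\le N_k'+2(\ell+1)sN_k$. Thus the nonnegative functions $H_k(p)=e^{2(\ell+1)sp}N_k(p)$ satisfy
\[
H_k'\ge(k+1)H_{k+1}\qquad(0\le k\le\ell).
\]
In particular $H_\ell(p)\ge N_\ell(0)$. Integrating repeatedly gives $H_k(p)\ge\binom{\ell}{k}p^{\ell-k}N_\ell(0)$ for $k=\ell,\dots,0$. Taking $k=0$ and $p=1/(2s)$, we obtain $N_\ell(0)\le e^{\ell+1}(2s)^\ell\le(15s)^\ell$.
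\end{proof}

\subsection{Random subcubes through a fixed point}

The next lemma is a switching lemma in which only the set of live variables is random.

\begin{Lem}\label{lem:switch}
Let $y\in\zon$, and let $W$ be a $p$-random subset of some $V\subseteq[n]$, where $p\le1/(120s)$. Then $\Pr[\dt(f_{y,W})\ge k]\le(60ps)^k$ for every integer $k\ge1$.
\end{Lem}

\begin{proof}
Consider the following decision tree for $f_{y,W}$. Let $Q$ be the set of variables queried so far, and let $u$ be $y$ with the answers written on $Q$. If no minimal block at $u$ lies inside $W\setminus Q$, the value is $f(u)$ and we stop. Otherwise we query all the variables of one such block, and repeat.

Each path in this tree gives a \emph{chain} $(B_1,b_1,\dots,B_q,b_q)$. Here the $B_j$ are disjoint, $b_j\in\zo^{B_j}$, and $B_j$ is a minimal block at the point obtained by writing $b_1,\dots,b_{j-1}$ into $y$. The definition of a chain does not involve $W$. There are $2^{\ell-1}$ sequences of block sizes with sum $\ell$. So by Lemma \ref{lem:blocks} there are at most $2^{\ell-1}2^\ell(15s)^\ell$ chains of total size $\ell$. Each lies inside $W$ with probability at most $p^\ell$. Hence the tree has depth at least $k$ with probability at most $\frac12\sum_{\ell\ge k}(60ps)^\ell\le(60ps)^k$.
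\end{proof}

We also need to know that an influential variable stays influential when the subcube is enlarged at random.

\begin{Lem}\label{lem:persist}
Let $i\in R(f_{y,W})$ and $\lambda\ge1$. Let $Y$ be a $p$-random subset of some $V\subseteq[n]\setminus W$, where $p\le1/2$. Then
\[
\E\big[\Inf_i(f_{y,W\cup Y})^{-\lambda}\big]\le\exp(2^{\lambda+2}ps)\cdot\Inf_i(f_{y,W})^{-\lambda}.
\]
\end{Lem}

\begin{proof}
Let $A$ be the set of points at which $i$ is sensitive for $f$. Each $a\in A$ has at most $2s$ neighbors outside $A$, because $a\oplus e_j\notin A$ forces $j$ to be sensitive at $a$ or at $a\oplus e_i$.

For $U\supseteq W$, the number $\mu(U)=\Inf_i(f_{y,U})>0$ is the density of $A$ in the subcube through $y$ with free variables $U$. For $j\notin U$, let $\theta_j$ be the fraction of the points $a$ of $A$ in this subcube for which $a\oplus e_j\notin A$. Then $\sum_j\theta_j\le2s$ and $\mu(U\cup\{j\})\ge(1-\theta_j/2)\mu(U)$. By convexity, $(1-\theta/2)^{-\lambda}\le1+2^\lambda\theta$ for $\theta\in[0,1]$. Therefore
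\[
\sum_{j\in V\setminus U}\big(\mu(U\cup\{j\})^{-\lambda}-\mu(U)^{-\lambda}\big)\le2^{\lambda+1}s\,\mu(U)^{-\lambda}.
\]
By \eqref{eq:russo}, the function $\phi(p)=\E[\mu(W\cup Y)^{-\lambda}]$ satisfies $\phi'\le2^{\lambda+2}s\phi$ on $[0,1/2]$. The lemma follows.
\end{proof}

The following quantity will govern the cost of one round of the protocol.

\begin{Def}\label{def:demand}
Let $W_1,\dots,W_r$ be disjoint sets of variables, and put $F_v=f_{y,W_1\cup\dots\cup W_v}$. The \emph{demand} $d(f,y;W_1,\dots,W_r)$ is the least integer $d\ge r$ such that $\dt(F_1)\le d$ and, for all $v\le r$,
\[
I(F_v)\le2^d\qquad\text{and}\qquad\Inf_i(F_v)\ge2^{-d}\ \text{ for every } i\in R(F_1).
\]
\end{Def}

The demand is finite, and appending a set to the sequence cannot decrease it.

Call a sequence of random disjoint sets \emph{$p$-sparse} if each set, conditioned on any subcollection of the others, is a $p'$-random subset of some $V$ with $p'\le p$. Both $p'$ and $V$ may depend on the conditioning. Put
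\[
p_\lambda=\frac1{120\cdot8^\lambda s}.
\]

\begin{Lem}\label{lem:demand}
If $\lambda\ge1$ and $W_1,\dots,W_r$ is $p_\lambda$-sparse, then for every $y\in\zon$,
\[
\E\big[2^{\lambda d(f,y;W_1,\dots,W_r)}\big]\le2^{6\lambda r}.
\]
\end{Lem}

\begin{proof}
By Lemma \ref{lem:switch}, for any point $u$ and any $p$-random set $W$ with $p\le p_\lambda$,
\begin{equation}\label{eq:dtmoment}
\E\big[8^{\lambda\dt(f_{u,W})}\big]\le\sum_{k\ge0}(8^\lambda\cdot60ps)^k\le2 .
\end{equation}
Let $k=\dt(F_1)$. Then $\sum_{i\in R(F_1)}\Inf_i(F_1)^{-\lambda}\le2^k4^{\lambda k}\le8^{\lambda k}$. Reveal $W_2,\dots,W_v$ in turn and apply Lemma \ref{lem:persist}, noting that $\exp(2^{\lambda+2}p_\lambda s)\le2$. This gives
\[
\E\sum_{i\in R(F_1)}\Inf_i(F_v)^{-\lambda}\le2^v .
\]

Next fix $v$. For $w\le v$, let $U_w$ be the union of the sets $W_1,\dots,W_v$ other than $W_w$. Then
\[
I(F_v)=\sum_{w\le v}\E_a\big[I(f_{y[U_w\leftarrow a],W_w})\big]\le\sum_{w\le v}\E_a\big[\dt(f_{y[U_w\leftarrow a],W_w})\big].
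\]
Given $a$ and the sets making up $U_w$, the $\lambda$-th moment of the depth on the right is at most $2$, by \eqref{eq:dtmoment}. Jensen's inequality now gives $\E[I(F_v)^\lambda]\le2v^\lambda$.

By its definition, the demand $d$ satisfies
\[
2^{\lambda d}\le2^{\lambda r}+2^{\lambda k}+2^\lambda\sum_{v\le r}\Big(I(F_v)^\lambda+\sum_{i\in R(F_1)}\Inf_i(F_v)^{-\lambda}\Big).
\]
The right side has expectation at most $2^{\lambda r}+2+2^\lambda r(2r^\lambda+2^r)\le5\cdot2^{3\lambda r}\le2^{6\lambda r}$.
\end{proof}

\subsection{Walking to a random point}\label{sec:walk}

Give each variable $i$ an independent uniform label $\beta(i)\in[m]$. The \emph{batch} $W_v$ consists of the variables with label $v$; it is empty for $v>m$. Fix $x\in\zon$, let $z\in\zon$ be uniform and independent of $\beta$, and set
\[
y^{(t)}=x[W_1\cup\dots\cup W_t\leftarrow z].
\]
This is a walk from $x$ to $z$. We show that the demands along it add up to $O(m)$, with a strong tail bound.

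\begin{Lem}\label{lem:walk}
Let $\lambda\ge1$ and $m\ge\max\{8(\rho+1),\,4/p_{16\lambda}\}$. Fix $r_1,\dots,r_q\in[\rho]$, put $t_j=r_1+\dots+r_{j-1}$, and assume $t_q<m$. Let
\[
D_j=d\big(f,y^{(t_j)};W_{t_j+1},\dots,W_{t_j+r_j+1}\big).
\]
Then $\E\big[2^{\lambda(D_1+\dots+D_q)}\big]\le2^{14\lambda m}$.
\end{Lem}

\begin{proof}
We cannot condition on the whole past, since the last batches would then be dense among the remaining variables. Instead we split the indices $j$ into $16$ groups, according to the parity of $j$ and the value of $\lfloor8t_j/m\rfloor$. Fix a nonempty group $\Gamma$, and let $t$ be the least $t_j$ with $j\in\Gamma$. All the batches listed in the demands $D_j$, $j\in\Gamma$, have labels in $(t,t+m/4]$.

Condition on $y^{(t)}$, on any collection of batches with labels in this interval, and on the bits of $z$ in those batches. The labels of the other variables remain independent. Let $i$ be one of these variables. If $y^{(t)}_i\ne x_i$, then $\beta(i)\le t$. If $y^{(t)}_i=x_i$, then by Bayes' rule $\beta(i)$ is distributed in proportion to the following weights: $1/2$ for each label at most $t$, and $1$ for each unrevealed label in $(t,m]$. The total weight is at least $m-t/2-m/4\ge m/4$. So every unrevealed batch with label above $t$ is a $p$-random subset of a known set, with $p\le4/m\le p_{16\lambda}$.

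Now let $j\in\Gamma$. Condition on $y^{(t)}$, on the batches with labels in $(t,t_j]$, and on the bits of $z$ in them. This determines $y^{(t_j)}$. It also determines $D_{j'}$ for every earlier $j'\in\Gamma$, since $j'\le j-2$ implies $t_{j'}+r_{j'}+1\le t_j$. By the previous paragraph, the batches listed in $D_j$ form a $p_{16\lambda}$-sparse sequence under this conditioning. Applying Lemma \ref{lem:demand} to the members of $\Gamma$ from last to first, we get
\[
\E\big[2^{16\lambda\sum_{j\in\Gamma}D_j}\big]\le2^{96\lambda\sum_{j\in\Gamma}(r_j+1)} .
\]
H\"older's inequality over the $16$ groups bounds the expectation in the lemma by $2^{6\lambda\sum_j(r_j+1)}$. Finally, $\sum_j(r_j+1)\le2(m+\rho)\le9m/4$.
\end{proof}

\section{Efficient formulas for low sensitivity functions}

In this section we prove Theorem \ref{thm:universal}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:count}.

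\subsection{The communication game}

Alice holds $(f,x)$ and Bob holds $(g,x')$, where $f,g\in\calF(s,n)$, $f(x)=1$ and $g(x')=0$. They must output either a coordinate $i$ with $x_i\ne x'_i$, or a point $q$ with $f(q)\ne g(q)$.

The players share random batches $W_1,\dots,W_m$ as in Section \ref{sec:walk}, with $m$ to be chosen later. At \emph{time} $t$, Alice has a point $y$ and Bob has a point $y'$. These are obtained from $x$ and $x'$ by writing the same commonly known bits on $W_1\cup\dots\cup W_t$, and they satisfy
\begin{equation}\label{eq:invariant}
f(y)\ne g(y').
\end{equation}
Initially $t=0$. If $t\ge m$, then $y=y'$ and the players output this point. Otherwise they play a \emph{round}. Within a round we write
\[
F_r=f_{y,W_{t+1}\cup\dots\cup W_{t+r}},\qquad G_r=g_{y',W_{t+1}\cup\dots\cup W_{t+r}},
\]
\[
d_r=\max\big\{d(f,y;W_{t+1},\dots,W_{t+r}),\ d(g,y';W_{t+1},\dots,W_{t+r})\big\}.
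\]
A \emph{jump of length $r$} is a commonly known point $a$ with $F_r(a)\ne G_r(a)$. Given a jump, the players copy $a$ onto the next $r$ batches and move to time $t+r$. This preserves \eqref{eq:invariant}. Each round ends with a jump, or with a coordinate where $y$ and $y'$ differ. Such a coordinate has not been overwritten, so it is a valid output.

The players use further shared randomness through \emph{draws}. To draw an object, they look at a fresh public sample, and each sends one bit to accept or reject it. They repeat this until both accept. In every draw, each player will reject a sample with probability at most
\[
\eta=2^{-24}.
\]
The \emph{cost} of a procedure is the number of bits sent, not counting those spent on rejected samples.

We will use binary search in the following form. Suppose the players hold lists of $2^k$ elements of $\F_3$ with different sums, or lists of $2^k$ signs with different products. By repeatedly comparing the totals of the first halves, they find an index where the lists differ, using $O(k)$ bits.

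\subsection{Crossing one batch}

Call $i\in R(F_1)$ and $i'\in R(G_1)$ a pair of \emph{candidates} if either $i\ne i'$, or $i=i'$ and $y_i\ne y'_i$.

\begin{Lem}\label{lem:batch}
At cost $O(d_1)$, the players learn $d_1$ and obtain one of the following:
\begin{enumerate}
\item a jump of length $1$;
\item candidates $i$, known to Alice, and $i'$, known to Bob, together with a commonly known set $E$ such that $E\cap R(F_1)=\{i\}$ and $E\cap R(G_1)=\{i'\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $F=F_1$ and $G=G_1$, so that $F(y)\ne G(y')$. The players exchange their demands in unary and set $k=4d_1+24$. They draw a uniform map $h:[n]\to\F_2^k$ together with an independent uniform $z\in\zon$. Put $h(S)=\sum_{j\in S}h(j)$. Alice accepts if $h$ is injective on $R(F)$ and $S\mapsto h(S)$ is injective on the Fourier support of $F$. She rejects with probability at most $\frac12(4^{d_1}+16^{d_1})2^{-k}\le\eta$. Bob does the same for $G$.

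For $\alpha\in\F_2^k$ let $F^\alpha=\sum_{S:h(S)=\alpha}\hat F(S)\chi_S$, and define $G^\alpha$ likewise. Each of these functions is either zero or a nonzero multiple of one character. For $w\in\F_2^k$, define $\pi(w)\in\zon$ by $\pi(w)_j=\langle h(j),w\rangle$. Since $\chi_S(\pi(w))=(-1)^{\langle h(S),w\rangle}$, we have in $\F_3$
\[
F^\alpha(a)=2^{-k}\sum_{w}(-1)^{\langle\alpha,w\rangle}F(a\oplus\pi(w)),
\]
and similarly for $G$. So if both players know $\alpha$ and $a$ with $F^\alpha(a)\ne G^\alpha(a)$, then binary search over $w$ finds a jump $a\oplus\pi(w)$.

Since $\sum_\alpha F^\alpha(y)\ne\sum_\alpha G^\alpha(y')$, binary search finds an $\alpha$ with $F^\alpha(y)\ne G^\alpha(y')$. The players exchange $F^\alpha(z)$ and $G^\alpha(z)$. If these differ, they find a jump as above. Suppose that they agree. The common value is nonzero, since otherwise both functions would vanish identically. Thus $F^\alpha$ and $G^\alpha$ are multiples of characters $\chi_S$ and $\chi_T$. From $F^\alpha(y)=F^\alpha(z)\chi_S(y\oplus z)$ and its analogue for $G$, we get
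\[
\chi_S(y\oplus z)\ne\chi_T(y'\oplus z).
\]
Binary search over the $2^k$ fibers of $h$ finds a fiber $E$ with
\begin{equation}\label{eq:fiber}
\chi_{S\cap E}(y\oplus z)\ne\chi_{T\cap E}(y'\oplus z).
\end{equation}

The players now exchange $F^\alpha(z\oplus\one_E)$ and $G^\alpha(z\oplus\one_E)$, and again find a jump if these differ. If they agree, then $|S\cap E|$ and $|T\cap E|$ have the same parity. The fiber $E$ contains at most one element of $R(F)$ and at most one of $R(G)$. By \eqref{eq:fiber}, the sets $S\cap E$ and $T\cap E$ are not both empty. Hence $S\cap E=\{i\}$ and $T\cap E=\{i'\}$ for some $i$ and $i'$. If $i=i'$, then \eqref{eq:fiber} says that $y_i\ne y'_i$.
\end{proof}

\subsection{Turning a collision into a long jump}

Say that $E$ \emph{isolates $i$ for $F$ at level $c$} if
\[
i\in E,\qquad\Inf_i(F)\ge2^{-c},\qquad\sum_{j\in E\setminus\{i\}}\Inf_j(F)\le2^{-c-30}.
\]

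\begin{Lem}\label{lem:separate}
Suppose that $E$ isolates $i$ for $F_r$ and $i'$ for $G_r$, both at level $c$. Suppose both players know $r$, $c$, and a set $E'\subseteq E$ that contains $i'$ but not $i$. Then they can find a jump of length $r$ at cost $O(c)$.
\end{Lem}

\begin{proof}
By \eqref{eq:triangle}, $\Inf_{E'}(F_r)\le2^{-c-30}$ and $\Inf_{E'}(G_r)\ge2^{-c-1}$. The players draw a list of $2^{c+6}$ independent uniform points. Alice accepts if $F_r(z)=F_r(z\oplus\one_{E'})$ for every $z$ in the list. Bob accepts if $G_r(z)\ne G_r(z\oplus\one_{E'})$ for some $z$ in the list. Their rejection probabilities are at most $2^{-24}$ and $e^{-32}$ respectively.

Bob sends the index of such a $z$. Exactly one of $z$ and $z\oplus\one_{E'}$ is a jump, and exchanging $F_r(z)$ and $G_r(z)$ reveals which.
\end{proof}

We can now describe a full round.

\myalgo{Round}{
{\bf Input:} A time $t<m$ and points $y,y'$ satisfying \eqref{eq:invariant}.\\
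{\bf Output:} A jump of length at most $\rho$, or a coordinate where $y$ and $y'$ differ.
\begin{enumerate}
\item Apply Lemma \ref{lem:batch}. If it gives a jump, return it. Otherwise it gives $i$, $i'$ and $E$. Set $r=1$ and $c=d_1$.
\item If $r=\rho$, exchange the names $i$ and $i'$. If they are equal, return this coordinate. If not, return the jump given by Lemma \ref{lem:separate} for $(E,r,c)$ and $E'=\{i'\}$.
\item Otherwise set $c^+=2c$, and find the largest $r^+\le\rho$ with $d_{r^+}\le c^+$. Draw a uniform map $h:[n]\to\zo^{2c^++54}$. Alice accepts if the fiber of $h$ containing $i$ isolates $i$ for $F_{r^+}$ at level $c^+$. Bob does the same with $i'$ and $G_{r^+}$.
\item Exchange $h(i)$ and $h(i')$, and let $E^+$ be the fiber containing $i'$.\\
If $h(i)\ne h(i')$, return the jump given by Lemma \ref{lem:separate} for $(E,r,c)$ and $E'=E\cap E^+$.\\
If $h(i)=h(i')$, replace $(E,r,c)$ by $(E^+,r^+,c^+)$ and go to Step 2.
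\end{enumerate}}

\begin{Lem}\label{lem:round}
The output of {\bf Round} is valid, and in each of its draws each player rejects a sample with probability at most $\eta$. There is an absolute constant $C\in\mathbb N$ such that the cost of a round never exceeds $Cd_{\rho+1}$, and is at most $Cd_{r+1}$ if the round returns a jump of length $r$.
\end{Lem}

\begin{proof}
We claim that the following hold whenever Step 2 is reached:
\begin{enumerate}
\item[(a)] $E$ isolates $i$ for $F_r$ and $i'$ for $G_r$ at level $c$;
\item[(b)] $d_r\le c\le2d_{r+1}$, and moreover $c\le d_{r+1}$ if $r<\rho$.
\end{enumerate}
After Step 1 they follow from Lemma \ref{lem:batch} and Definition \ref{def:demand}. The acceptance rule in Step 3 preserves (a). For (b), note that $r^+\ge r$. If $r^+<\rho$, then $c^+<d_{r^++1}$ by maximality. If $r^+=\rho$, then $c^+=2c\le2d_{r+1}\le2d_{\rho+1}$. This proves the claim. The output is valid by (a), and because $i$ and $i'$ are candidates.

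In Step 3 we have $\Inf_i(F_{r^+})\ge2^{-c^+}$ and $I(F_{r^+})\le2^{c^+}$. So the other variables in the fiber of $i$ have expected total influence at most $2^{-c^+-54}$. By Markov's inequality, Alice rejects with probability at most $2^{-24}$. The same holds for Bob. The other draws were checked in Lemmas \ref{lem:batch} and \ref{lem:separate}.

One pass through Steps 2--4 costs $O(c)$. Indeed, names are exchanged only when $\rho\le d_\rho\le c$. To find $r^+$, each player announces the largest length in $[\rho]$ whose demand on his or her side is at most $c^+$; this length is at most $c^+$. Since $c$ doubles in each pass, the total cost is $O(c)$ for the latest value of $c$. Both cost bounds now follow from (b). A round that ends in Step 1 costs $O(d_1)$.
\end{proof}

\subsection{Small-depth formulas}

A randomized protocol that is short for most coin tosses on each pair of inputs does not by itself give a formula. We need conditions on Alice's input and on Bob's input \emph{separately} that together force the protocol to be short. We get them from a union bound over all transcripts. This is possible because $C$ is an absolute constant, while $\lambda$ in Lemma \ref{lem:walk} may be as large as we like.

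\begin{proof}[Proof of Theorem \ref{thm:universal}]
Set
\[
\lambda=24C,\qquad m=\max\{8(\rho+1),\,4/p_{16\lambda}\},\qquad L=14\lambda m=O(s+\log n).
\]
The public randomness consists of the labels $\beta$, and of an independent sample for every partial transcript after which the protocol calls for one. The flow of control, the message formats, the sample spaces and the jump lengths are all determined by the transcript alone. We let a malformed message halt the protocol. Then every bit string $\sigma$ can be read as a transcript, whether or not any inputs produce it.

Fix such a $\sigma$. Every jump that it specifies has the form $z\oplus b$. Here $z$ is a uniform point from a sample of that round, and $b$ is determined by $\sigma$ and by hash functions that are independent of $z$. Thus, for fixed $\sigma$, the jumps are uniform, mutually independent, and independent of $\beta$. We are not conditioning on the event that $\sigma$ occurs.

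\medskip\noindent\emph{Good inputs.}
Fix $(f,x)$ with $f\in\calF(s,n)$. We view it as Alice's input if $f(x)=1$, and as Bob's otherwise. For each $\sigma\in\zo^L$ we define two random variables.

Let $t_1,\dots,t_q<m$ be the starting times of the rounds begun in $\sigma$. For $j<q$ let $r_j$ be the length of the jump in round $j$, and put $r_q=\rho$. Let $y_j$ be the result of applying the first $j-1$ jumps to $x$. Define
\[
D(\sigma)=\sum_{j=1}^q d\big(f,y_j;W_{t_j+1},\dots,W_{t_j+r_j+1}\big).
\]
The tuple $(\beta,y_1,\dots,y_q)$ has the same distribution as $(\beta,y^{(t_1)},\dots,y^{(t_q)})$ in Lemma \ref{lem:walk}. By Markov's inequality,
\[
\Pr[D(\sigma)>L/(8C)]\le2^{14\lambda m}\cdot2^{-3L}=2^{-2L}.
\]

Let $N(\sigma)$ be the number of samples along $\sigma$ that a player holding $(f,x)$ would reject. The player's rule depends only on $(f,x)$, $\beta$, the transcript so far and the earlier samples. Outside a real execution, the rule may be undefined or may reject with probability more than $\eta$. In those cases we declare that the player accepts, which changes no real execution. There are at most $L$ samples, and each is rejected with probability at most $\eta$ given $\beta$ and the earlier ones. Hence
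\[
\Pr[N(\sigma)>L/8]\le2^L\eta^{L/8}=2^{-2L}.
\]

Call $(f,x)$ \emph{good} for the public randomness if $D(\sigma)\le L/(8C)$ and $N(\sigma)\le L/8$ for all $\sigma\in\zo^L$. By the union bound, each $(f,x)$ is good with probability at least $1-2^{1-L}\ge0.999$.

\medskip\noindent\emph{Two good inputs give a short execution.}
Fix the public randomness, and suppose that both players hold good inputs. Assume that they send at least $L$ bits, and let $\sigma$ consist of the first $L$. Write $D,N$ for Alice's values on $\sigma$, and $D',N'$ for Bob's. By Lemma \ref{lem:round}, the total cost incurred in $\sigma$ is at most $C(D+D')$. Each rejected sample takes two more bits, and at most one sample is only partly answered. Therefore
\[
L\le C(D+D')+2(N+N')+2\le\frac L4+\frac L2+2,
\]
which is false since $L>8$. So the players produce a valid output within $L$ bits.

\medskip\noindent\emph{The formula.}
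Encode $(f,x)$ as $x$ followed by the truth table of $f$. Let $X_b$ be the set of encodings of good pairs with $f(x)=b$. With the randomness fixed, the protocol is deterministic, and on $X_1\times X_0$ it finds a position where the encodings differ. Theorem \ref{thm:kw} gives a formula $\Phi$ of depth at most $L$ that outputs $f(x)$ on every good pair.

Consider the transcripts of length at most $L$ that end by reaching a time $t\ge m$. They form a prefix-free set that does not depend on the randomness, so there are at most $2^L$ of them. Each specifies a point, which is assembled from its jumps and is therefore uniformly distributed. These are the only points at which $\Phi$ can read the truth table. We take them as $q_1,\dots,q_{2^L}$, padding the list with uniform points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:simon} we may discard irrelevant variables and assume $2\le n\le8^s$. Hardwire the values $f(q_j)$ into the formula of Theorem \ref{thm:universal}. This gives a random formula in $x$, of depth $O(s)$, that is correct at each point with probability at least $0.999$. By the Chernoff bound, the majority of $O(n)$ independent copies errs at each point with probability less than $2^{-n}$. So some choice of the copies computes $f$ everywhere. Majority on $O(n)$ bits has formulas of depth $O(\log n)=O(s)$ \cite{Valiant}.
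\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
A formula of depth at most $k$ can be padded to a full binary tree of depth $k$. There are two choices for each gate and $2n+2$ for each leaf. So such formulas compute at most $(4n+4)^{2^k}$ functions. Take $k=O(s)$.
\end{proof}

\section{Self-correction}\label{sec:correct}

We use two results of \cite{GNSTW}. The first is that distinct sensitivity $s$ functions differ on at least a $4^{-s}$ fraction of the cube. Applied to $f(x)$ and $f(x\oplus e_i)$, it shows that every relevant variable of such a function has influence at least $4^{-s}$. The second is established in their analysis of the recursive majority corrector.

\begin{Lem}[{\cite[Section 4.2]{GNSTW}}]\label{lem:reduce}
There is a constant $\kappa$ such that the following holds whenever $f\in\calF(s,n)$ and $\delta(\tilde f,f)\le2^{-\kappa s}$. For every $k\ge1$, a randomized procedure making $2^{O(k)}$ non-adaptive queries to $\tilde f$ returns $f(z)$ with probability at least $0.99$, for all $z$ outside a set of density at most $2^{-\kappa s(1+1/(20s))^k}$.
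\end{Lem}

In \cite{GNSTW} the recursion is continued until the exceptional set is empty. We stop at $k=O(s)$, and use Theorem \ref{thm:universal} to pass from random points to arbitrary ones.

\begin{proof}[Proof of Theorem \ref{thm:correct}]
Let $A$ be any constant. Apply Lemma \ref{lem:reduce} with a suitable $k=O(s)$, and take the majority of $O(s)$ repetitions. With $2^{O(s)}$ queries to $\tilde f$, this computes $f$ at a uniformly random point with error probability at most $2^{-As}$. It therefore suffices to give an algorithm with error at most $0.005$ that makes $2^{O(s)}$ non-adaptive queries to $f$ itself, each of them uniformly distributed. We then choose $A$ large enough for a union bound over these queries.

\myalgo{Local Self-corrector}{
{\bf Input:} $x\in\zon$, and access to $f$ at uniformly distributed points.
\begin{enumerate}
\item Let $M=1000\cdot64^s$. Choose $h:[n]\to[M]$ and $a\in\zon$ uniformly. For $w\in\zo^M$ define $g(w)=f\big(a\oplus(w_{h(1)},\dots,w_{h(n)})\big)$.
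\item For each $j\in[M]$ let $E_j=\{i:h(i)=j,\ x_i\ne a_i\}$. Compare $f(z)$ with $f(z\oplus\one_{E_j})$ at $\lceil4^s\ln(1000M)\rceil$ independent uniform points $z$. Set $w^*_j=1$ if they ever differ, and $w^*_j=0$ otherwise.
\item Sample $(\Phi,q_1,\dots,q_{2^L})$ from Theorem \ref{thm:universal} for $\calF(s,M)$. Return $\Phi\big(w^*,g(q_1),\dots,g(q_{2^L})\big)$.
\end{enumerate}}

Since $\log M=O(s)$, there are $2^{O(s)}$ queries. They are non-adaptive and each is uniform; in Step 3 this is due to the shift by $a$.

By Theorem \ref{thm:simon}, $h$ is injective on $R(f)$ except with probability $1/1000$. Assume that it is. Then $g$ arises from $f$ by renaming the relevant variables and negating some of them, so $g\in\calF(s,M)$. Each $E_j$ contains at most one relevant variable. We have $\Inf_{E_j}(f)\ge4^{-s}$ if it contains one, and $\Inf_{E_j}(f)=0$ otherwise. Hence, except with probability $1/1000$, we have $w^*_{h(i)}=x_i\oplus a_i$ for all $i\in R(f)$, and so $g(w^*)=f(x)$. Step 3 returns $g(w^*)$ except with probability $1/1000$.
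\end{proof}

\noindent{\bf Discussion.} The query bound is optimal up to the constant in the exponent, by the argument that Alon and Weinstein \cite{AlonW} used for juntas. Let $f$ be the AND of a random set of $s$ variables. Let $\tilde f$ equal $f$ on points of weight at most $2n/3$, and $0$ elsewhere. For large $n$ we have $\delta(\tilde f,f)\le2^{-\kappa s}$. Any fixed query returns $1$ with probability at most $(2/3)^s$. A corrector run at $x=1^n$ must distinguish $\tilde f$ from the zero function, so it needs $\Omega((3/2)^s)$ queries.

Theorem \ref{thm:correct} bounds the number of queries. The answers are processed by a formula of size $2^{O(s)}$, but we make no claim about the time needed to construct that formula.

\section{Conclusion and open problems}

The largest formula depth of a sensitivity $s$ function is $\Theta(s)$. The largest formula size, the largest circuit size, and the query complexity of local self-correction are all $2^{\Theta(s)}$. Our method leaves the following questions open.

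\begin{enumerate}
\item The constant in Theorem \ref{thm:main} is very large, and we have not tried to optimize it. What is its true value?
\item Our formulas use negations even when $f$ is monotone. Does every monotone sensitivity $s$ function have a monotone formula of depth $O(s)$?
\item Gopalan et al.\ \cite{GNSTW} asked for $\mathsf{TC}^0$ circuits of size $n^{O(s)}$ for sensitivity $s$ functions. Do they exist, and can the size even be $2^{O(s)}$?
\end{enumerate}

\end{document}
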